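# Exact dimensionality without conformality: arbitrary driving laws and the sharp regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feng and Hu proved that ergodic measures of conformal $C^1$ iterated function systems are exact dimensional. We prove exact dimensionality, with a Ledrappier–Young formula, for non-conformal $C^{1+\alpha}$ systems that contract on average. No separation is assumed, and the law of the maps need not be discrete. We also show that Hölder continuity of the derivative cannot be replaced by any weaker modulus of continuity, even for two planar maps with strong separation.

## 1. Introduction

For a probability measure $\mu$, let $\underline d(\mu,x)$ and $\overline d(\mu,x)$ be the lower and upper limits of $\log\mu(B(x,r))/\log r$ as $r\to0$. The measure is *exact dimensional* if both equal the same constant $\mu$-almost everywhere. For a finite iterated function system (IFS), $\pi$ denotes the coding map.

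### Previous results

Feng and Hu [FH] proved that $\pi_*m$ is exact dimensional for every ergodic $m$, if the IFS is $C^1$ and conformal or is a direct product of such systems. Bárány and Käenmäki [BK] treated classes of self-affine measures, and Feng [F] treated all ergodic measures of finite affine systems that contract on average. Rapaport [R] and Ledrappier and Lessa [LL] treated Furstenberg measures of discrete random walks.

The strongest nonlinear results are the following.

* Brown and Rodriguez Hertz [BRH] proved exact dimensionality of ergodic stationary measures of random $C^{1+\alpha}$ diffeomorphisms with negative exponents. They assume that the driving law is **discrete with finite entropy**. They also treat more general fibred systems under a finite entropy condition. Brown and Lee [BL] allow hyperbolic measures when the law is finitely supported.
* Mukherjee [M] allows arbitrary driving laws and $C^1$ diffeomorphisms, provided **all Lyapunov exponents are equal** and negative.

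These papers leave two questions open.

1. Is discreteness needed when there are several exponents? See [BRH, §2.5] and [M, §1.2].
2. What regularity guarantees exact dimensionality for a finite contracting IFS? See [BRH].

We answer both.

### Setting

Let $\Lambda$ be a Polish space and let $(a,x)\mapsto f_a(x)$ be a Borel map $\Lambda\times\mathbb R^d\to\mathbb R^d$. Let $(\xi_n,X_n)_{n\in\mathbb Z}$ be a stationary ergodic process in $\Lambda\times\mathbb R^d$ with
$$X_{n+1}=f_{\xi_n}(X_n).$$
We realise it on its sequence space $(\Omega,\mathbb P)$, with shift $T$. Put $\xi^+=(\xi_n)_{n\ge0}$ and $\mathbf X=(X_n)_{n\ge0}$.

A measurable function $L\ge1$ is *tempered* if $\log L(T^n\omega)=o(|n|)$ almost surely as $n\to\pm\infty$. This holds whenever $\log L$ is integrable. Our hypotheses are as follows.

* **(H1)** There are $\alpha>0$ and a tempered $L$ such that $|X_0|\le L$, the map $f_{\xi_0}$ is $C^1$ on $B(X_0,1/L)$, and on this ball $\|Df_{\xi_0}(y)-Df_{\xi_0}(X_0)\|\le L|y-X_0|^\alpha$.
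* **(H2)** The cocycle $A=Df_{\xi_0}(X_0)$ satisfies $\log^+\|A\|\in L^1$, and its top Lyapunov exponent is negative.
* **(H3)** Either $-\infty$ is not an exponent, or $\xi_0$ is discrete with finite entropy.
* **(H4)** The mutual information $I(\xi_{-1};\xi^+)$ is finite.

Condition (H4) holds for every i.i.d. sequence $(\xi_n)$. It also holds whenever $\xi_0$ has finite entropy.

Write the distinct finite exponents as $-\lambda_1>\dots>-\lambda_s$, and set $\lambda_0=0$ and $\lambda_{s+1}=\infty$. For sequences in $\mathbb R^d$ and $0\le j\le s$, define
$$\mathbf y\sim_j\mathbf z\iff\limsup_{n\to\infty}\tfrac1n\log|y_n-z_n|<-\lambda_j .$$
In §2 we construct a random variable $Z_j$ which, given $\xi^+$, labels the $\sim_j$-class of $\mathbf X$. Define
$$h_j=I(\xi_{-1};Z_j\mid\xi^+),\qquad \Delta=\sum_{j=1}^s h_j\Big(\frac1{\lambda_j}-\frac1{\lambda_{j+1}}\Big).$$

### Results

**Theorem A.** *Assume (H1)–(H3). Then every $h_j$ is finite, and the conditional law of $X_0$ given $\xi^+$ is almost surely exact dimensional, of dimension $\Delta$. If (H4) also holds, then the law of $X_0$ is exact dimensional, of dimension $\Delta$.*

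A *modulus* is a continuous, concave, nondecreasing function $\varpi$ on $[0,\infty)$ that vanishes exactly at $0$. It is *Hölder* if $\varpi(t)=O(t^\alpha)$ as $t\to0$ for some $\alpha>0$. A map $S$ is $C^{1,\varpi}$ if $\|DS(x)-DS(y)\|\le C\varpi(|x-y|)$.

**Theorem B.**

1. *There are two contracting $C^1$ diffeomorphisms of $\mathbb R^2$, with strong separation, such that the projection $\mu$ of the $(\frac12,\frac12)$ Bernoulli measure satisfies*
$$\underline d(\mu,x)\le\frac{\log2}{5}<\frac{\log 2}{9/2}\le\overline d(\mu,x)\quad\text{for $\mu$-a.e. }x.$$
2. *For every non-Hölder modulus $\varpi$, there are two contracting $C^{1,\varpi}$ diffeomorphisms of $\mathbb R^2$, with strong separation, and an ergodic $m$, such that $\underline d(\pi_*m,\cdot)<\overline d(\pi_*m,\cdot)$ almost everywhere.*

**Corollary C (question 1).** *Let $M$ be a closed manifold. Let $\nu$ be any Borel probability measure on $\mathrm{Diff}^1(M)$ with*
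$$\int\big(\log^+\|f\|_{C^{1+\alpha}}+\log^+\|f^{-1}\|_{C^1}\big)\,d\nu(f)<\infty .$$
*Then every ergodic $\nu$-stationary measure with negative top exponent is exact dimensional.*

*In particular, for any random walk on $SL_d(\mathbb R)$ with $\int\log\|g\|\,d\nu<\infty$, the law of the unstable Oseledets flag is exact dimensional.*

**Corollary D (question 2).** *For a modulus $\varpi$, the following are equivalent.*

* *$\varpi$ is Hölder.*
* *For every finite IFS of $C^{1,\varpi}$ contractions, in every dimension, and every ergodic $m$, the measure $\pi_*m$ is exact dimensional.*

*In the Hölder case the maps may overlap, be non-injective and have critical points.*

Thus conformality can be removed from the Feng–Hu theorem exactly at the price of a Hölder derivative.

**Corollary E.** *Mukherjee's $C^1$ theorem does not extend to two distinct negative exponents. Moreover, some $C^1$ diffeomorphism of $S^3$ has a horseshoe whose measure of maximal entropy is not exact dimensional.*

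So the Barreira–Pesin–Schmeling theorem [BPS] fails in class $C^1$. Tong [T] proved a $C^1$ version under a domination hypothesis.

We use Lyapunov charts as in [LY], and we condition on the future as in [F]. The rest of the proof of Theorem A differs from those works. The lower bound comes from one likelihood-ratio martingale, and the upper bound from a pointwise data-processing inequality. Neither uses Lipschitz holonomies or a count of symbolic cylinders.

## 2. Strong stable classes

Products of tempered functions are tempered. If $L$ is tempered and $c>0$, then $\sup_{n\ge0}e^{-cn}L\circ T^{\pm n}$ is tempered, and $\max_{|k|\le ct}L(T^k\omega)=e^{o(t)}$ almost surely.

We use the semi-invertible Oseledets theorem [FLQ] with its tempered estimates [DF], in the following form. For $0\le j\le s$ there is a measurable splitting $\mathbb R^d=E_\omega\oplus V_\omega$ such that $A$ maps $E_\omega$ isomorphically onto $E_{T\omega}$ and maps $V_\omega$ into $V_{T\omega}$. Whenever $\lambda_j<\beta<\gamma<\lambda_{j+1}$, there is a tempered $C$ such that for $u\in E$, $v\in V$ and $n\ge0$,
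$$|A^nu|\ge C^{-1}e^{-\beta n}|u|,\qquad |A^nv|\le Ce^{-\gamma n}|v|,\qquad |u|+|v|\le C|u+v|.$$
Here $E=0$ if $j=0$. Also $V=0$ if $j=s$ and $-\infty$ is not an exponent.

### Charts

Fix $j$ and rationals $\lambda_j<\beta<\gamma<\lambda_{j+1}$. Choose $\beta'\in(\lambda_j,\beta)$ and $\gamma'\in(\gamma,\lambda_{j+1})$. Define norms, depending on $\omega$, by
$$\|u\|=\sup_{n\ge0}e^{-\beta'n}|A^{-n}u|,\quad \|v\|=\sup_{n\ge0}e^{\gamma'n}|A^nv|,\quad\|u+v\|=\max(\|u\|,\|v\|).$$
Then $|w|/2\le\|w\|\le C|w|$ with $C$ tempered. Moreover $\|Au\|\ge e^{-\beta'}\|u\|$ and $\|Av\|\le e^{-\gamma'}\|v\|$.

By (H1), the remainder $f_{\xi_0}(X_0+y)-X_1-Ay$ has Lipschitz constant as small as we wish, in these norms, on a norm ball whose inverse radius is tempered. Extend the remainder to $\mathbb R^d$ by the radial retraction onto this ball, which is 2-Lipschitz.

We obtain Lipschitz maps $F_\omega:\mathbb R^d\to\mathbb R^d$ that fix $0$ and equal $f_{\xi_0}(X_0+\cdot)-X_1$ on that ball. For $w=y-z$ and $w'=F_\omega y-F_\omega z$ they satisfy
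$$\|w'_V\|\le e^{-\gamma}\|w\|,\qquad\text{and}\qquad \|w'_E\|\ge e^{-\beta}\|w\|\ \text{ if }\|w_E\|\ge\|w_V\|. \tag{1}$$

Call $w$ *slow* if $w\ne0$ and $\|w_E\|\ge\|w_V\|$. Let $(w_n)_{n\ge N}$ be the difference of two orbits of the maps $F_{T^n\omega}$. By (1), if $w_n$ is slow, then $w_{n+1}$ is slow and $\|w_{n+1}\|\ge e^{-\beta}\|w_n\|$. If $w_{n+1}$ is not slow, then $\|w_{n+1}\|\le e^{-\gamma}\|w_n\|$. So either
$$\|w_n\|\le e^{-\gamma(n-N)}\|w_N\|\quad\text{for all }n\ge N, \tag{2}$$
or else $\liminf\frac1n\log|w_n|\ge-\beta$.

Write $F^n=F_{T^{n-1}\omega}\circ\dots\circ F_\omega$. Define $G_n:E_\omega\to E_{T^n\omega}$ by $G_nu=(F^nu)_E$. It satisfies $\|G_nu-G_nu'\|\ge e^{-\beta n}\|u-u'\|$. So it is injective and proper, and by invariance of domain it is a surjective homeomorphism.

**Lemma 1.** *For every $F$-orbit $(y_n)_{n\ge N}$ there is a unique $u\in E_\omega$ such that $w_n=F^nu-y_n$ satisfies (2). It depends continuously on $y_N$, and*
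$$u=\lim_nG_n^{-1}\big((y_n)_E\big),\qquad \|u\|\le\frac{2e^{\beta N}}{1-e^{\beta-\gamma}}\|y_N\|.$$

*Proof.* Put $u_n=G_n^{-1}((y_n)_E)$. The vector $F^nu_n-y_n$ is not slow. Hence $F^ku_n-y_k$ is not slow for any $N\le k\le n$, and (2) holds up to time $n$.

By (1), the point $p=F^Nu_n$ satisfies $\|p_V\|\le e^{\beta-\gamma}\|p_E\|$ and $\|p_E\|\ge e^{-\beta N}\|u_n\|$. Since $p-y_N$ is not slow,
$$\|p_E\|-\|y_N\|\le e^{\beta-\gamma}\|p_E\|+\|y_N\|.$$
So $u_n$ obeys the stated bound, and every limit point of $(u_n)$ satisfies (2).

Two distinct points of $E_\omega$ have a slow difference, so at most one of them satisfies (2). This gives uniqueness and convergence. The map $y_N\mapsto u$ is locally bounded with closed graph, hence continuous. ∎

Fix an invariant Borel set $\Omega_0$ of full measure on which the above holds for all $j$ and all rational $\beta,\gamma$.

Write $f^n=f_{\xi_{n-1}}\circ\dots\circ f_{\xi_0}$ and $O_\omega(z)=(f^nz)_{n\ge0}$. A sequence $\mathbf z$ is an *eventual orbit* for $\omega$ if $z_{n+1}=f_{\xi_n}(z_n)$ for all large $n$. It is *admissible* if in addition $\mathbf z\sim_0\mathbf X$. We write $0^k\mathbf z$ for $\mathbf z$ preceded by $k$ zeros.

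If $\mathbf z$ is admissible, then $z_n-X_n$ is eventually an $F$-orbit in every chart, by temperedness. Moreover:

> (∗) Two admissible sequences are $\sim_j$-equivalent if and only if their difference satisfies (2), from any time $N$ after which both are $F$-orbits.

Clearly (2) implies $\sim_j$. Conversely, suppose they are $\sim_j$-equivalent. Apply the dichotomy in a chart $(\beta_1,\gamma)$ with $\beta_1$ close to $\lambda_j$. It shows that the exponential rate of the difference is at most $-\gamma$. This excludes the second alternative in the chart $(\beta,\gamma)$.

**Lemma 2.** *The following hold on an invariant set of full measure.*

**(a)** *Let $0\le j\le s$ and let $\gamma\in(\lambda_j,\lambda_{j+1})$ be rational. There is a tempered $K$ such that $O_\omega(z)$ is admissible whenever $|z-X_0|\le1/K$. If also $O_\omega(z)\sim_j\mathbf X$, then $|f^nz-X_n|\le e^{-\gamma n}$ for all $n\ge0$; and if moreover $V=0$, then $z=X_0$.*

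**(b)** *Let $1\le j\le s$, let $b>\lambda_j$ and let $\delta>0$. For all large $t$, all $0\le k\le t/b$ and all $z\in B(X_0,e^{-t})$, there is $z'\in B(X_{-k},\delta)$ such that $O_{T^{-k}\omega}(z')$ is admissible for $T^{-k}\omega$ and*
$$O_{T^{-k}\omega}(z')\sim_j0^kO_\omega(z).$$

**(c)** *For $1\le j\le s$ there is a Borel map $\zeta_j$ from $\Lambda^{\mathbb N}\times(\mathbb R^d)^{\mathbb N}$ to a Polish space with two properties. First, for admissible $\mathbf y$ and any eventual orbit $\mathbf z$,*
$$\zeta_j(\xi^+,\mathbf y)=\zeta_j(\xi^+,\mathbf z)\iff\mathbf y\sim_j\mathbf z.$$
*Second, $z\mapsto\zeta_j(\xi^+,O_\omega(z))$ is continuous at $X_0$.*

*Proof.* (a) In a chart with $j=0$, the maps $F_\omega$ are uniform contractions. So an orbit starting sufficiently close to $X_0$ approaches $\mathbf X$ exponentially and never leaves the balls of any one prescribed chart. The inverse of the required initial distance is tempered, by the remarks opening this section. Thus each chart has a tempered $K$ such that
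$$f^nz=X_n+F^n(z-X_0)\quad\text{for all }n\ge0\text{ and }|z-X_0|\le1/K, \tag{3}$$
and these orbits are admissible. Now apply (∗) with $N=0$ and enlarge $K$. If $V=0$, every nonzero vector is slow, so (2) forces $z=X_0$.

(b) Take a chart with $\beta<b$. Apply Lemma 1 at $T^{-k}\omega$, with $N=k$ and $y_N=z-X_0$. It gives $u$ with $|u|\le e^{-(1-\beta/b)t+o(t)}$, uniformly in $k$ and $z$. Put $z'=X_{-k}+u$. For large $t$, (3) applies to $z$ at $\omega$ and to $z'$ at $T^{-k}\omega$. The claim follows.

(c) Choose a Borel map $\Theta(\eta,\cdot):[0,1]\to\Omega$, jointly Borel in $\eta$, that sends Lebesgue measure to $\mathbb P(\cdot\mid\xi^+=\eta)$. Sample $t_1,t_2,\dots$ independently and uniformly from $[0,1]$, and put $\omega_m(\eta)=\Theta(\eta,t_m)$. By Fubini we can fix the $t_m$ so that, for almost every $\omega$, the points $\omega_m=\omega_m(\xi^+(\omega))$ satisfy:

* $\omega_m\in\Omega_0$ and $\xi^+(\omega_m)=\xi^+(\omega)$ for every $m$;
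* $X_0(\omega)$ lies in the closure of $\{X_0(\omega_m):m\ge1\}$.

By (a), we then have $\mathbf X(\omega)\sim_0\mathbf X(\omega_m)$ for some $m$.

Fix one chart for the index $j$. Given $(\eta,\mathbf z)$, let $m$ be least such that $\omega_m(\eta)\in\Omega_0$ and $\mathbf z\sim_0\mathbf X(\omega_m)$. Using the chart along $\omega_m$, set
$$\zeta_j(\eta,\mathbf z)=\Big(m,\ \lim_nG_n^{-1}\big((z_n-X_n(\omega_m))_E\big)\Big)\in\mathbb N\times\mathbb R^d .$$
If $m$ or the limit does not exist, assign an extra isolated value.

The first property follows from Lemma 1 and (∗) at $\omega_m$. For the second, (a) with $j=0$ shows that the orbits of points $z$ near $X_0(\omega)$ approach $\mathbf X(\omega)$ at a uniform exponential rate. They therefore have the same $m$, and they are $F$-orbits along $\omega_m$ from a common time $N$. Continuity follows from Lemma 1 and the continuity of $f^N$ at $X_0$. ∎

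Define $Z_j=\zeta_j(\xi^+,\mathbf X)$. Off a null set, two sample points have the same $(\xi^+,Z_j)$ exactly when they have the same $\xi^+$ and $\sim_j$-equivalent orbits. Hence $h_j$ does not depend on our choices.

Put
$$\mathcal G_k=\sigma(\xi_n:n\ge-k),\qquad\mathcal Z^j_k=\sigma\big((\xi^+,Z_j)\circ T^{-k}\big).$$
The relation $\sim_j$ is shift invariant, so $(\xi^+,Z_j)\circ T^{-1}$ determines $(\xi^+,Z_j)$. Since all spaces are standard Borel, we have, modulo null sets,
$$\mathcal Z_k^j\vee\mathcal G_{k+1}\subset\mathcal Z^j_{k+1}. \tag{4}$$

Below, $\mu$ is the law of $X_0$ and $\mu^+$ is its conditional law given $\xi^+$. The parameter $t$ runs through the positive integers.

## 3. Theorem A: the lower bound

Let $\kappa(da\mid\eta)$ be the law of $\xi_{-1}$ given $\xi^+=\eta$. By definition, $h_j\in[0,\infty]$ is the relative entropy of the law of $(\xi_{-1},\xi^+,Z_j)$ with respect to
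$$\mathbb Q_j=\kappa(da\mid\eta)\,\mathbb P(\xi^+\in d\eta,\ Z_j\in dy).$$

Fix real numbers $h'_j<h_j$. The Donsker–Varadhan formula states that the relative entropy of $P$ with respect to $Q$, on a Polish space, is the supremum of $\int\phi\,dP-\log\int e^\phi dQ$ over bounded continuous $\phi$. Choose such a $\phi_j$ with value greater than $h_j'$, and put
$$g_j(a,\eta,y)=\frac{e^{\phi_j(a,\eta,y)}}{\int e^{\phi_j(a',\eta,y)}\,\kappa(da'\mid\eta)} .$$
Then $\log g_j$ is bounded and continuous in $y$, and
$$\int g_j(a,\eta,y)\,\kappa(da\mid\eta)=1\quad\text{for every }\eta,y. \tag{5}$$
Jensen's inequality gives $\mathbb E\log g_j(\xi_{-1},\xi^+,Z_j)>h'_j$.

Write $\ell_j(\omega,\mathbf z)=g_j\big(\xi_{-1},\xi^+,\zeta_j(\xi^+,\mathbf z)\big)$. By Lemma 2(c) and bounded convergence, there is $\delta>0$ such that the bounded, universally measurable functions
$$\varphi_j(\omega)=\inf_{z'\in B(X_0,\delta)}\log\ell_j(\omega,O_\omega(z'))$$
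satisfy $\mathbb E\varphi_j>h_j'$.

Choose $b_j\in(\lambda_j,\lambda_{j+1})$ for $1\le j\le s$. Put $n_j=\lfloor t/b_j\rfloor$ and $n_{s+1}=0$. For $z\in\mathbb R^d$ define
$$M_t(z)=\prod_{j=1}^s\ \prod_{n_{j+1}\le k<n_j}\ell_j\big(T^{-k}\omega,\,0^kO_\omega(z)\big).$$
The factor with index $k$ has the form $g_j(\xi_{-k-1},\xi^+\circ T^{-k},y)$, where $y$ is $\mathcal G_k$-measurable for fixed $z$. Integrate out $\xi_{-n_1},\dots,\xi_{-1}$ in this order, using (5). For $\rho=\mu$ and for $\rho=\mu^+$ this gives
$$\mathbb E\int M_t\,d\rho=1 .$$
By Markov's inequality and the Borel–Cantelli lemma, almost surely $\int M_t\,d\rho\le t^2$ for all large $t$.

On the other hand, Lemma 2(b), (c) and Birkhoff's theorem give, uniformly for $z\in B(X_0,e^{-t})$,
$$\log M_t(z)\ge\sum_j\sum_{n_{j+1}\le k<n_j}\varphi_j(T^{-k}\omega)\ge\sum_j(n_j-n_{j+1})h_j'-o(t).$$
Therefore
$$\rho\big(B(X_0,e^{-t})\big)\le\exp\Big(-\sum_j(n_j-n_{j+1})h'_j+o(t)\Big).$$
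Let $b_j\downarrow\lambda_j$ and $h_j'\uparrow h_j$. Almost surely,
$$\underline d(\mu,X_0)\ge\Delta\quad\text{and}\quad\underline d(\mu^+,X_0)\ge\Delta .$$
Local dimensions in $\mathbb R^d$ are at most $d$ almost everywhere. So every $h_j$ is finite.

## 4. Theorem A: the upper bound

For a discrete random variable $Q$ and a $\sigma$-algebra $\mathcal A$, write
$$p(Q\mid\mathcal A)=\sum_q1_{\{Q=q\}}\,\mathbb P(Q=q\mid\mathcal A),\qquad i(Q\mid\mathcal A)=-\log p(Q\mid\mathcal A).$$

**Lemma 3.** *Let $\mathcal A\subset\mathcal B\cap\mathcal C$ be $\sigma$-algebras. Let $J>0$ be a random variable such that*
$$\mathbb E[W/J\mid\mathcal B]\le\mathbb E[W\mid\mathcal A]\quad\text{for all $\mathcal C$-measurable }W\ge0. \tag{6}$$
*Then, outside an event of probability at most $t^{-2}$,*
$$i(Q\mid\mathcal A)\le i(Q\mid\mathcal B)+i(Q\mid\mathcal C)+\log J+2\log t .$$

*Proof.* Omitting terms with zero denominator, we have almost surely
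$$\frac{p(Q\mid\mathcal B)\,p(Q\mid\mathcal C)}{p(Q\mid\mathcal A)\,J}\le\sum_q\frac{\mathbb P(Q=q\mid\mathcal B)}{\mathbb P(Q=q\mid\mathcal A)}\cdot\frac{\mathbb P(Q=q\mid\mathcal C)}{J}.$$
By (6), the conditional expectation of the right side given $\mathcal B$ is at most $\sum_q\mathbb P(Q=q\mid\mathcal B)=1$. Apply Markov's inequality. ∎

Let $Q_t$ be the cube containing $X_0$ in the grid of side $e^{-t}$. Choose rationals $\gamma_j\in(\lambda_{j-1},\lambda_j)$ for $1\le j\le s+1$, and now put $n_j=\lceil t/\gamma_j\rceil$. If $-\infty$ is not an exponent, take instead $\gamma_{s+1}=\infty$ and $n_{s+1}=0$.

**Lemma 4.** *Almost surely $i(Q_t\mid\mathcal A_t)=o(t)$ for each of the choices*
$$\mathcal A_t=\mathcal Z^j_{n_{j+1}}\ (1\le j\le s),\qquad\mathcal A_t=\mathcal G_{n_1},\qquad\mathcal A_t=\sigma(\xi_{-n_1},\dots,\xi_{-1}).$$

*Proof.* In the last two cases set $j=0$. Put $n=n_{j+1}$, fix $\delta>0$, and let $K$ be given by Lemma 2(a). Let $\Omega_t$ be the part of our full-measure set on which $K\circ T^{-n}\le e^{\delta t}$ and $|X_{-n}|\le e^{\delta t}$. Almost every point lies in $\Omega_t$ for all large $t$.

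Suppose two points of $\Omega_t$ lie in the same atom of $\mathcal A_t$, and their values of $X_{-n}$ differ by at most $e^{-\delta t}$. By Lemma 2(a), their values of $X_0$ differ by at most $e^{-t}$. When $n=0$ we use the case $V=0$ of that lemma.

So $Q_t$ takes at most $Ce^{2d\delta t}$ values on the intersection of $\Omega_t$ with any atom. Consequently
$$\mathbb P\big(\Omega_t\cap\{p(Q_t\mid\mathcal A_t)<e^{-(2d+1)\delta t}\}\big)\le Ce^{-\delta t}.$$
Apply the Borel–Cantelli lemma and let $\delta\to0$. ∎

### The conditional law

Since $h_j<\infty$, the law of $(\xi_{-1},\xi^+,Z_j)$ has a density with respect to $\mathbb Q_j$. Let $J_j$ be this density evaluated at $(\xi_{-1},\xi^+,Z_j)$. Then $\log J_j$ is integrable with mean $h_j$.

The same function is the density of the law of $Z_j$ given $\mathcal G_1$ with respect to its law given $\mathcal G_0$. Hence
$$\mathbb E[W/J_j\mid\mathcal G_1]\le\mathbb E[W\mid\mathcal G_0]\quad\text{for all $\mathcal Z_0^j$-measurable }W\ge0.$$
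By (4), $W/J_j$ is $\mathcal Z^j_1$-measurable, so this inequality can be iterated. We obtain (6) with
$$\mathcal A=\mathcal G_{n_{j+1}},\quad\mathcal B=\mathcal G_{n_j},\quad\mathcal C=\mathcal Z^j_{n_{j+1}},\quad J=\prod_{n_{j+1}\le k<n_j}J_j\circ T^{-k}.$$
Lemmas 3 and 4, the Borel–Cantelli lemma and Birkhoff's theorem give, almost surely,
$$i(Q_t\mid\mathcal G_{n_{j+1}})\le i(Q_t\mid\mathcal G_{n_j})+(n_j-n_{j+1})h_j+o(t).$$
Sum over $j$ and use $i(Q_t\mid\mathcal G_{n_1})=o(t)$:
$$i(Q_t\mid\mathcal G_{n_{s+1}})\le\sum_{j=1}^s(n_j-n_{j+1})h_j+o(t).$$

If $-\infty$ is an exponent, then $H(\xi_0)<\infty$ by (H3). The chain rule and Birkhoff's theorem then give, for $n=n_{s+1}$,
$$i(Q_t\mid\mathcal G_0)\le i(Q_t\mid\mathcal G_n)+\sum_{k<n}i(\xi_{-1}\mid\mathcal G_0)\circ T^{-k}\le i(Q_t\mid\mathcal G_n)+nH(\xi_0)+o(t).$$

In either case, letting $\gamma_j\uparrow\lambda_j$ yields
$$\limsup_t\tfrac1t\,i(Q_t\mid\mathcal G_0)\le\Delta\quad\text{a.s.} \tag{7}$$
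We have $i(Q_t\mid\mathcal G_0)=-\log\mu^+(Q_t)$ and $Q_t\subset B(X_0,\sqrt d\,e^{-t})$. So $\overline d(\mu^+,X_0)\le\Delta$. With §3, this proves the first part of Theorem A.

### Removing the conditioning

Assume (H4). Let $\nu$ be the law of $\xi_0$ and put $I=I(\xi_{-1};\xi^+)$. Let $\psi$ be the conditional $\nu$-density of $\xi_{-1}$ given $\xi^+$, evaluated at $\xi_{-1}$. Then $\mathbb E\log\psi=I$.

Given $\mathcal G_0$, the block $(\xi_{-n},\dots,\xi_{-1})$ has $\nu^n$-density $\prod_{k<n}\psi\circ T^{-k}$. Let $q_n$ be its unconditional density, evaluated at the block. We claim that
$$\liminf_n\tfrac1n\log q_n\ge I\quad\text{a.s.} \tag{8}$$

We use the sandwich argument of Algoet and Cover [AC]. Define $\psi_m$ like $\psi$, but condition only on $\xi_0,\dots,\xi_{m-1}$. As a function of the block, $\prod_{m\le k<n}\psi_m\circ T^{-k}$ is a probability density with respect to $\nu^n$. Its ratio to $q_n$ therefore has expectation at most one, and is almost surely at most $n^2$ for large $n$. By Birkhoff's theorem, the left side of (8) is at least $I(\xi_{-1};\xi_0,\dots,\xi_{m-1})$. This quantity increases to $I$, which proves (8).

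Now take $n=n_1$. Condition (6) holds with $\mathcal A$ trivial and
$$\mathcal B=\mathcal G_0,\qquad\mathcal C=\sigma(\xi_{-n},\dots,\xi_{-1}),\qquad J=q_n^{-1}\prod_{k<n}\psi\circ T^{-k}.$$
By (8) and Birkhoff's theorem, $\log J\le o(t)$. Lemmas 3 and 4 give
$$-\log\mu(Q_t)\le i(Q_t\mid\mathcal G_0)+o(t).$$
By (7), $\overline d(\mu,X_0)\le\Delta$ almost surely. This proves Theorem A. ∎

**Remark.** Neither (H3) nor (H4) can be dropped. Let $(X_n)$ be i.i.d. with an arbitrary law on $[0,1]$. The constant maps $f_{\xi_n}\equiv X_{n+1}$ satisfy (H1), (H2) and (H4). The maps $f_{\xi_n}(x)=X_{n+1}+(x-X_n)/2$ satisfy (H1)–(H3).

## 5. Proof of Theorem B

The notation in this section is independent of §§2–4.

We perturb a diagonal affine system so that its two exponents appear equal on some ranges of scales and remain distinct on others. Merging exponents by small rotations is the Bochi–Mañé mechanism [B]; see also the example of Bocker and Viana [BV]. Here the rotations may depend only on the maps already applied, and they must be realised as derivatives near the attractor.

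Let $\sigma$ be the shift on $\Sigma=\{1,2\}^{\mathbb N}$. Put
$$\tau_1=2,\qquad\tau_2=-1,\qquad H_i=\operatorname{diag}(e^{\tau_i},e^{-\tau_i}),\qquad A_i=e^{-5}H_i .$$
For an ergodic measure $m$ on $\Sigma$, let $h$ be its entropy and let $\bar\tau=\int\tau_{\omega_1}\,dm$. Let $R_\theta$ denote rotation by $\theta$.

A *$(q,\varepsilon,\eta)$-perturbation* for $m$ is a function $B(\omega)=R_{\theta(\omega)}H_{\omega_1}$ such that $\theta$ depends only on $\omega_1,\dots,\omega_q$, we have $|\theta|\le\varepsilon$, and
$$\int\log\|B_q\|\,dm\le\eta q,\qquad\text{where }B_n(\omega)=B(\omega)B(\sigma\omega)\cdots B(\sigma^{n-1}\omega).$$

**Proposition 5.** *Let $\varpi$ be a modulus, and let $m$ be ergodic with $h>0$ and $\bar\tau>0$. Suppose there are $(q_k,\varepsilon_k,\eta_k)$-perturbations with*
$$q_k\to\infty,\qquad\eta_k\to0,\qquad\varepsilon_k/\varpi(e^{-20kq_k})\to0. \tag{9}$$
*Then there are contracting $C^{1,\varpi}$ diffeomorphisms $S_1,S_2$ of $\mathbb R^2$, with strong separation and with $DS_i=A_i$ on the attractor, such that almost everywhere*
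$$\underline d(\pi_*m,\cdot)\le\frac h5<\frac h{5-\bar\tau}\le\overline d(\pi_*m,\cdot).$$

### 5.1. Proof of Proposition 5

Let $\mathcal S$ be the set of pairs
$$S_i(z)=A_iz+\big(\tfrac{(-1)^i}2,0\big)+u_i(z),\qquad i=1,2,$$
where $u_i$ vanishes outside the unit disc $\mathbb D$ and $\operatorname{Lip}u_i\le e^{-8}$. This set is convex, and compact in the uniform norm. Its members satisfy
$$e^{-8}|z-z'|\le|S_iz-S_iz'|\le e^{-2}|z-z'|,\qquad S_i\mathbb D\subset B\big((\tfrac{(-1)^i}2,0),0.06\big).$$
In particular, strong separation holds.

Write $\pi_S$ for the coding map, $K_S$ for the attractor and $\mu_S=(\pi_S)_*m$. The following facts are immediate.

* The sets $\pi_S[w]$ with $|w|=q$ have diameters at most $2e^{-2q}$ and mutual distances at least $10e^{-8q}$.
* $\|\pi_S-\pi_{S'}\|_\infty\le2\|S-S'\|_\infty$.
* For $r<1$, the $r$-neighbourhood of either coordinate projection of $K_S$ has length at most $C\sqrt r$. Indeed, $K_S$ is covered by $2^q$ sets of diameter $2e^{-2q}$, and $\log2<1$.

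Given $S$ and $q$, choose smooth functions $0\le\phi_w\le1$, for $|w|=q$, as follows. The function $\phi_w$ equals $1$ within distance $2e^{-8q}$ of $\pi_S[w]$, vanishes beyond distance $4e^{-8q}$, and satisfies $\|D^l\phi_w\|\le Ce^{8lq}$ for $l=1,2$. The supports are disjoint and lie in $\mathbb D$.

Call $S\in\mathcal S$ *flat* if it is smooth, $\operatorname{Lip}u_i<e^{-8}$, and $DS_i=A_i$ near $K_S$. The affine pair is flat. If $S$ is flat and $q$ is large, then $S_i(z)-A_iz$ is constant on the support of each $\phi_w$.

We measure perturbations in the complete norm
$$\|u\|_*=\|u\|_\infty+\|Du\|_\infty+\sup_{z\ne z'}\frac{\|Du(z)-Du(z')\|}{\varpi(|z-z'|)} .$$

**Lemma 6.** *Every flat $S$ is a $\|\cdot\|_*$-limit of flat pairs $S'$ with $\underline d(\mu_{S'},\cdot)\ge h/(5-\bar\tau)$ almost everywhere.*

*Proof.* We use Falconer's method of random translations [Fa]. Fix a large $q$ and put
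$$S^t_i=S_i+\sum_{|w|=q}t_{iw}\,\phi_w\cdot(1,0),$$
where $t$ ranges over a small cube about $0$ in $\mathbb R^{2^{q+1}}$. Then $\|\pi_{S^t}-\pi_S\|_\infty\le e^{-8q}$, and $S^t$ is flat. The first coordinate of $\pi_{S^t}\omega$ is
$$p_t(\omega)=p_0(\omega)+\sum_{n\ge0}a_n(\omega)\,t_{\omega_{n+1}\dots\omega_{n+q+1}},\qquad a_n(\omega)=\prod_{l=1}^ne^{\tau_{\omega_l}-5}.$$

Suppose $\omega$ and $\omega'$ have a common prefix of length exactly $k$, and put $n=\max(k-q,0)$. In $p_t(\omega)-p_t(\omega')$ the terms of index less than $n$ cancel. The two terms of index $n$ involve different parameters. So the coefficient of $t_{\omega_{n+1}\dots\omega_{n+q+1}}$ is at least
$$a_n(\omega)\Big(1-\sum_{l\ge1}e^{-3l}\Big)\ge\tfrac12a_k(\omega).$$
Let $0<b<h/(5-\bar\tau)$, so that $b<1$. Then
$$\iint|p_t(\omega)-p_t(\omega')|^{-b}\,dt\,dm(\omega')\le C'\sum_km[\omega_1\dots\omega_k]\,a_k(\omega)^{-b},$$
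with $C'$ independent of $\omega$. The sum is finite for almost every $\omega$, by the Shannon–McMillan–Breiman and Birkhoff theorems.

So for almost every $t$ and $\omega$ we have $\mu_{S^t}(B(\pi_{S^t}\omega,r))=O(r^b)$. Let $b\uparrow h/(5-\bar\tau)$ along a sequence. ∎

**Lemma 7.** *For every flat $S$ and $\delta>0$, there are a flat $S'$ with $\|S'-S\|_*<\delta$ and a radius $0<r<\delta$ such that*
$$m\big\{\omega:\mu_{S'}(B(\pi_{S'}\omega,r))\ge r^{h/5+\delta}\big\}>1-\delta .$$

*Proof.* Take $k$ large and let $B$ be the $k$-th perturbation. Write
$$q=q_k,\quad\varepsilon=\varepsilon_k,\quad n=kq,\quad r_1=e^{-20q},\quad r_2=e^{-20n}.$$
In this proof, constants $C$ are absolute. Define matrix-valued functions
$$M_i=\sum_{|w|=q}\phi_w\cdot\big(e^{-5}B(iw)-A_i\big).$$
They satisfy $\|D^lM_i\|\le C\varepsilon e^{8lq}$ for $l=0,1,2$.

The perturbation must be localised near the *new* attractor. We arrange this by a fixed point argument.

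For $U\in\mathcal S$, $l\in\{1,2\}$ and $\rho>0$, let $\chi^U_{l,\rho}:\mathbb R\to[0,1]$ be a smooth function with derivative bounded by $1/\rho$. We require that it equal $1$ within distance $\rho$ of the $l$-th coordinate projection of $K_U$, and vanish beyond distance $4\rho$. We obtain it by mollifying a fixed piecewise linear function of that distance, so it depends continuously on $U$. Put
$$g^U(z)=\Big(\int_{-\infty}^{z_l}\big(\chi^U_{l,r_1}-\chi^U_{l,r_2}\big)\Big)_{l=1,2}.$$
Since $\int\chi^U_{l,\rho}\le C\sqrt\rho$, we have $\|g^U\|_\infty\le Ce^{-10q}$, $\|Dg^U\|\le1$ and $\|D^2g^U\|\le C/r_2$. Hence $v_i=M_ig^U$ satisfies
$$\|v_i\|_\infty\le C\varepsilon e^{-10q},\qquad\|Dv_i\|\le C\varepsilon,\qquad\|D^2v_i\|\le C\varepsilon/r_2 .$$
Concavity and monotonicity give $\min(1,x/r_2)\le\varpi(x)/\varpi(r_2)$. Therefore
$$\|v_i\|_*\le C\varepsilon+C\varepsilon/\varpi(r_2).$$
By (9), this tends to $0$ as $k\to\infty$, uniformly in $U$.

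So for large $k$, the map $U\mapsto(S_i+M_ig^U)_{i=1,2}$ is a continuous self-map of $\mathcal S$. By Schauder's theorem it has a fixed point $S'$.

We have $\|\pi_{S'}-\pi_S\|_\infty\le e^{-8q}$. Hence $M_i$ is constant, equal to $e^{-5}B(iw)-A_i$, near $\pi_{S'}[w]$. Also $Dg^{S'}=0$ near $K_{S'}$. Thus $S'$ is flat.

If $z,z'\in K_{S'}$ and $|z-z'|\le r_1$, then
$$g^{S'}(z)-g^{S'}(z')=z-z'+O(\sqrt{r_2}).$$
Suppose $\omega$ and $\omega'$ share their first $n+11q$ symbols. Put $d_l=\pi_{S'}\sigma^l\omega-\pi_{S'}\sigma^l\omega'$. Then $|d_l|\le r_1$ for $0\le l\le n$, and so
$$d_l=e^{-5}B(\sigma^l\omega)\,d_{l+1}+O(e^{-10n})\qquad(0\le l<n).$$
We have $\|e^{-5}B\|\le e^{-3}$. We also have $\|B_n\|\ge1$, because $\det B_n=1$. For large $k$ it follows that
$$|d_0|\le e^{-5n}\|B_n(\omega)\|r_1+Ce^{-10n}\le e^{-5n}\|B_n(\omega)\|. \tag{10}$$

Subadditivity gives $\int\log\|B_n\|\,dm\le\eta_kn$. The integrand is nonnegative, so $\frac1n\log\|B_n\|\to0$ in probability as $k\to\infty$. Since $11q/n\to0$, we also have $-\frac1n\log m[\omega_1\dots\omega_{n+11q}]\to h$ in probability.

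Fix $c\in(0,1)$ with $h/(5-c)<h/5+\delta$, and take $r=e^{-(5-c)n}$. By (10), with probability tending to one, $B(\pi_{S'}\omega,r)$ contains the image of the cylinder $[\omega_1\dots\omega_{n+11q}]$, and this cylinder has measure at least $r^{h/5+\delta}$. ∎

Apply Lemmas 7 and 6 alternately. We obtain flat pairs $S^{(l)}$, for $l\ge1$, with coding maps $\pi_l$ and measures $\mu_l$, and radii $\rho_l<2^{-l}$. Outside a set of $m$-measure $2^{-l}$,
$$\mu_l(B(\pi_l\omega,\rho_l))\ \begin{cases}\ge\rho_l^{\,h/5+2^{-l}}&\text{for odd }l,\\ \le\rho_l^{\,h/(5-\bar\tau)-2^{-l}}&\text{for even }l.\end{cases}$$
We can also require $\|S^{(l+1)}-S^{(l)}\|_*\le2^{-l-3}\min_{i\le l}\rho_i$.

The limit $S$ lies in $\mathcal S$ and is $C^{1,\varpi}$. Its maps are diffeomorphisms, since $\operatorname{Lip}(A_i^{-1}u_i)<1$. By uniform convergence, $DS_i=A_i$ on $K_S$. Finally $\|\pi_S-\pi_l\|_\infty\le\rho_l/4$, so
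$$\mu_S(B(\pi_S\omega,\rho_l/2))\le\mu_l(B(\pi_l\omega,\rho_l))\le\mu_S(B(\pi_S\omega,2\rho_l)).$$
The Borel–Cantelli lemma completes the proof of Proposition 5. ∎

### 5.2. Proof of Theorem B(1)

Let $m$ be the $(\frac12,\frac12)$ Bernoulli measure, so $h=\log2$ and $\bar\tau=\frac12$. Given $\varepsilon,\eta>0$, we construct $(q,\varepsilon,\eta)$-perturbations with $q$ arbitrarily large.

Take a large integer $L$. Consider an automaton with states $-L+1,\dots,L$ and $*_1,\dots,*_M$, and the following transitions.

* The symbol $i$ sends an integer state $k$ to $\min(k+\tau_i,L)$, with $-L$ read as $*_1$.
* Both symbols send $*_l$ to $*_{l+1}$ for $l<M$, and send $*_M$ to $-L+1$.

Let $\Gamma<\infty$ be the expected time to reach $*_1$ from $-L+1$ under fair coin tosses. It does not depend on $M$, and we set $M=\lfloor\Gamma\rfloor$. The unrestricted walk has positive drift, so with positive probability it never falls below its starting point. Hence $\Gamma\to\infty$ as $L\to\infty$. The stationary probability of the starred states is $p=M/(M+\Gamma)$, which tends to $\frac12$.

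A long word of 1's sends every state to $L$. So there is an almost everywhere defined state $s(\omega)$ such that $\omega_1$ sends $s(\sigma\omega)$ to $s(\omega)$. Its law is the stationary law.

Attach the vector $v_k=(1,e^{-2k})$ to each integer $k$, and the vector $v_*=(0,e^{2L})$ to each starred state. Then
$$H_iv_k=e^{\tau_i}v_{k+\tau_i},\qquad H_iv_*=e^{-\tau_i}v_* .$$
To follow the automaton we need three kinds of correction: from $v_{L+1}$ or $v_{L+2}$ to $v_L$, from $v_{-L}$ to $v_*$, and from $v_*$ to $v_{-L+1}$. Each changes the direction by at most $e^{2-2L}$. The first two change the logarithm of the length by $O(e^{-2L})$. The third changes it by at most $2$ and occurs with probability at most $1/M$.

So there is a measurable $\theta$ with $|\theta|\le e^{2-2L}$ such that $B=R_\theta H_{\omega_1}$ satisfies
$$B(\omega)v_{s(\sigma\omega)}=e^{\psi(\omega)}v_{s(\omega)}$$
for a bounded function $\psi$. Since $\omega_1$ is independent of $s(\sigma\omega)$,
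$$\int\psi\,dm=\tfrac12(1-2p)+O(e^{-2L}+1/M).$$
This tends to $0$ as $L\to\infty$.

After a bounded change of basis, $B$ is triangular with diagonal entries $e^{\pm\psi}$. Its top exponent is therefore $|\int\psi\,dm|$. For large $L$ we thus have $|\theta|\le\varepsilon$ and $\int\log\|B_N\|\,dm<\eta N$ for some $N$.

This strict inequality persists if we replace $\theta$ by its conditional expectation given sufficiently many initial symbols. By subadditivity, every sufficiently large multiple $q$ of $N$ then gives a $(q,\varepsilon,\eta)$-perturbation.

Choose $(q_k,4^{-k},1/k)$-perturbations with $q_k\to\infty$, and put
$$\varpi(x)=\sum_k2^{-k}\min\big(1,xe^{20kq_k}\big).$$
Then (9) holds, and Proposition 5 applies. ∎

### 5.3. Proof of Theorem B(2)

Let $\varpi$ be non-Hölder and put $N_k=10^{k+1}$. We will choose integers $L_k$ inductively. Given $L_k$, choose a prime $P_k\in[N_kL_k,2N_kL_k]$ and put $q_k=N_kP_k$. We require $L_k>q_{k-1}$, where $q_0=1$, and
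$$e^{-L_k}\le\tfrac1k\,\varpi\big(e^{-40kN_k^2L_k}\big). \tag{11}$$
There are arbitrarily large such $L_k$. Otherwise $\varpi(e^{-cL})=O(e^{-L})$ along the integers for some $c>0$, and $\varpi$ would be Hölder.

**The measure.** Start with fair coin tosses. For each $k$, overwrite with 2's a block of $2L_k$ consecutive positions, repeated with period $P_k$. The phases are independent and uniform. Let $m$ be the resulting law, and let $m_k$ be the law when only the levels up to $k$ are used.

The primes are distinct. So these measures are factors of the product of a Bernoulli shift and an ergodic group rotation, and they are ergodic. The density of overwritten positions is at most $\sum_k2/N_k<1/10$. Hence all these measures have positive entropy and positive $\bar\tau$.

**The perturbations.** Fix $k$ and drop it from $L,N,P,q$. Let $\theta(\omega)=\arctan e^{-L}$ if $\omega$ begins with exactly $L$ or exactly $2L$ consecutive 2's. Let $\theta(\omega)=0$ otherwise.

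Over the last $2L$ symbols of a run of 2's of length at least $2L$, the product of the matrices $B$ is
$$W=\big(R_{\arctan e^{-L}}H_2^L\big)^2.$$
Its four factors move the horizontal direction successively to the directions $(1,0)$, $(1,e^{-L})$, $(e^{-L},1)$ and $(0,1)$. Hence $W_{11}=0$. Also $\|W\|\le e^{2L}$.

Condition on the phase at level $k$. Consider a window of $P$ positions with a level-$k$ block at its centre, and the sequence before this block is overwritten. Consider the event that
$$\Big|\sum_{l\in I}\tau_{\omega_l}-\bar\tau(m_{k-1})|I|\Big|<L$$
for every subinterval $I$ of the window extended by $2L+1$ positions on the right. Since $P\le2NL$, the ergodic theorem for $m_{k-1}$ shows that its probability tends to one as $L\to\infty$. Choose $L=L_k$ so large that it exceeds $1-1/N$.

On this event there is no run of $L$ consecutive 2's before overwriting. Afterwards there is exactly one such run, and its length is between $2L$ and $4L$. The product over the window is therefore
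$$\operatorname{diag}(e^a,e^{-a})\;W\;\operatorname{diag}(e^{a'},e^{-a'}),\qquad a,a'=\tfrac12\bar\tau(m_{k-1})P+O(L).$$
Since $W_{11}=0$ and $\bar\tau(m_{k-1})>0$, its norm is $e^{O(L)}$, with absolute constants. Off the event, the norm is at most $e^{2P}$. So the expected logarithm of the norm over one window is $O(L)$.

The first $q=NP$ positions consist of $N-1$ such windows and $P$ further positions. Thus
$$\int\log\|B_q\|\,dm_k\le O(NL)+2P=O(q/N).$$
The later levels affect the first $2q$ positions with probability at most
$$\sum_{l>k}\frac{2L_l+2q}{P_l}\le\sum_{l>k}\frac4{N_l}\le\frac1N.$$
Since $0\le\log\|B_q\|\le2q$, the bound $O(q/N)$ also holds for $m$.

We have constructed $(q_k,e^{-L_k},O(1/N_k))$-perturbations for $m$. Since $q_k\le2N_k^2L_k$, condition (11) implies (9). Proposition 5 applies. ∎

## 6. Proofs of the corollaries

**Corollary C.** Let $\mu$ be the stationary measure. Take the two-sided stationary process in which the $\xi_n$ are i.i.d. with law $\nu$, and $X_0$ has law $\mu$ and is independent of $\xi^+$. It is ergodic.

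Cover $M$ by finitely many small balls, and let $\Gamma$ be the union of their boundaries. By Fubini, the radii can be chosen so that $\log\operatorname{dist}(\cdot,\Gamma)\in L^1(\mu)$. Make the balls disjoint by successive removal, and send the pieces by charts to disjoint bounded regions of $\mathbb R^d$. Extend the conjugated maps by $0$ where they are undefined.

The resulting process satisfies (H1) with $\log L\in L^1$. Its exponents are those on $M$, so they are finite and negative. Condition (H4) holds by independence. Charts preserve local dimensions, so Theorem A applies.

For $SL_d(\mathbb R)$, the unstable Oseledets flag is an equivariant function of the past. Its law is therefore ergodic and stationary. If $\chi_1>\chi_2>\cdots$ are the distinct exponents of the matrices, its exponents on the corresponding flag manifold are the negative numbers $\chi_j-\chi_i$ with $i<j$. The $C^2$ norms of the actions of $g^{\pm1}$ are bounded by a polynomial in $\|g\|$, which gives the moment condition. ∎

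**Corollary D.** Suppose $\varpi$ is Hölder. Take the natural extension of $m$, indexed so that $(\xi_{-1},\xi_{-2},\dots)$ has law $m$. Put $X_n=\pi(\xi_{n-1},\xi_{n-2},\dots)$. Then (H1) holds with constant $L$, and (H2) holds by contraction. Conditions (H3) and (H4) hold because the alphabet is finite. So Theorem A applies. The converse is Theorem B(2). ∎

**Corollary E.** The maps in Theorem B(1) are affine outside $\mathbb D$, so they extend to $C^1$ diffeomorphisms of $\mathbb{RP}^2$. The measure $\mu$ is ergodic and stationary, with exponents $-9/2$ and $-11/2$. This proves the first assertion.

For the second, let $\ell_i$ be the increasing affine map of $I_i$ onto $[-1,1]$, where $I_1=[-\frac34,-\frac14]$ and $I_2=[\frac14,\frac34]$. Take a smooth diffeomorphism of $S^3$ which, in a chart, equals the affine horseshoe map
$$(y,z)\mapsto\big(\ell_iy,\ A_iz+(\tfrac{(-1)^i}2,0)\big)\quad\text{near }I_i\times\overline{\mathbb D}.$$
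Let $0\le\chi_i\le1$ be smooth cutoffs with disjoint compact supports, equal to $1$ near $I_i$. Precompose with the compactly supported $C^1$ diffeomorphism
$$(y,z)\mapsto\Big(y,\ z+\sum_i\chi_i(y)A_i^{-1}u_i(z)\Big).$$
The result equals $(\ell_iy,S_iz)$ on $I_i\times\mathbb D$. The measure of maximal entropy of its horseshoe is the product of an Ahlfors regular Cantor measure and $\mu$. Its local dimension therefore fails to exist almost everywhere. ∎
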